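\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1.25in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{main}{Theorem}
\newtheorem{maincorollary}[main]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\wt}{\widetilde}
\newcommand{\hq}{/\!\!/}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\ad}{ad}

\title[Ellipticity of leaves]{Ellipticity of the leaves of singular Riemannian foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the leaves of a singular Riemannian foliation of a simply connected, closed, rationally elliptic manifold are rationally elliptic. The same holds for ellipticity over any field.
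\end{abstract}

\maketitle

A simply connected, or more generally nilpotent, space is \emph{rationally elliptic} if its rational homology and its rational homotopy both have finite total dimension. The Bott--Grove--Halperin conjecture predicts this property for simply connected, closed manifolds of almost non-negative curvature. Proofs of the conjecture in the presence of symmetry start from the fact that the orbits of a compact Lie group are elliptic (see \cite{GH,GWY}).

Singular Riemannian foliations generalize decompositions into orbits, but their leaves need not be homogeneous, even in round spheres (see \cite{FKM,Rad}). Grove, Wilking, and Yeager \cite{GWY} asked whether the topology of the leaves is nevertheless restricted. As formulated by Khalili Samani and Radeschi \cite{KR}, the question is this: if a simply connected, closed manifold of almost non-negative curvature carries a singular Riemannian foliation with closed leaves, is each leaf finitely covered by a nilpotent space that is rationally elliptic? Khalili Samani and Radeschi proved the nilpotence, and they pointed out that a full affirmative answer would imply the Bott--Grove--Halperin conjecture. Our first theorem shows that the ambient manifold is the only obstacle:

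\begin{main}\label{thm:A}
Let $M$ be a simply connected, closed, rationally elliptic Riemannian manifold. Every leaf of every singular Riemannian foliation of $M$ has rationally elliptic universal cover. If the leaves are closed, then each is finitely covered by a nilpotent, rationally elliptic manifold.
\end{main}

There is no assumption on the curvature, the codimension, or the leaf space. Since $M$ is itself a leaf of a foliation, the question has an affirmative answer for a given $M$ if and only if $M$ is rationally elliptic. In its general form, the question is therefore equivalent to the Bott--Grove--Halperin conjecture, which we do not address. It is settled unconditionally for spheres, homogeneous spaces, biquotients, cohomogeneity one manifolds \cite{GH}, and almost non-negatively curved manifolds of cohomogeneity two \cite{GWY}.

Apart from the case of orbits, Theorem \ref{thm:A} was known for fiber bundles (see Halperin \cite{Hal}) and in codimension one (see Grove--Halperin \cite{GH}, cf.\ \cite[Corollary 6.1]{DGK}). To our knowledge it is new for round spheres, whose foliations are the local models for all others and have not been classified.

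Theorem \ref{thm:A} follows from a statement that holds whether or not $M$ is elliptic.

\begin{main}\label{thm:B}
Let $L$ be a leaf of a singular Riemannian foliation with closed leaves on a simply connected, closed manifold $M$, and let $\cF$ be the homotopy fiber of the inclusion $L \to M$. The connecting homomorphism
\[\partial : \pi_{i+1}(M)\otimes\Q \to \pi_i(\cF)\otimes\Q\]
is surjective for all large $i$. Equivalently, $\pi_i(L)\otimes\Q \to \pi_i(M)\otimes\Q$ is injective for all large $i$.
\end{main}

The method also works in positive characteristic. Given a field $k$, call a connected manifold $N$ \emph{$k$-elliptic} if $\pi_i(N)$ is finitely generated for all $i \geq 2$ and $\dim H_i(\Omega\wt N;k)$ grows at most polynomially in $i$. For $k = \Q$, the growth condition says that the universal cover $\wt N$ is rationally elliptic.

\begin{main}\label{thm:C}
Let $k$ be a field. Every leaf of every singular Riemannian foliation of a simply connected, closed, $k$-elliptic manifold is $k$-elliptic.
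\end{main}

The corresponding result for fiber bundles is due to F\'elix, Halperin, and Thomas \cite{FHTserre}. Together, Theorems \ref{thm:A} and \ref{thm:C} give the following:

\begin{maincorollary}\label{cor:D}
Let $M$ be a closed Riemannian manifold homotopy equivalent to a simply connected, compact homogeneous space or biquotient, for example a homotopy sphere. If $L$ is a leaf of a singular Riemannian foliation of $M$ with closed leaves, then $L$ is elliptic over every field, $\chi(L) \geq 0$, and $\dim H_*(L;\Q) \leq 2^{\dim L}$.
\end{maincorollary}

The formulation of Theorem \ref{thm:B} follows the work of DeVito and Kennard \cite[Section 2]{DK} on cohomogeneity one manifolds. They transfer information from $M$ to a principal orbit by computing the connecting homomorphism of $\cF \to G/H \to M$, using the list of possible $\cF$ in \cite{GH}. No such list exists in higher codimension, where $\cF$ has been controlled only under assumptions on the quotient (see \cite{GWY,KR2}). We show that the cokernel of $\partial$ can be controlled without knowing $\cF$. For a fiber bundle, a class in $\pi_*(L)$ that dies in $M$ is a Gottlieb element and so has trivial Whitehead products \cite{Got}. Our main new tool, Proposition \ref{pro:action}, extends this across the singular leaves, up to an error built from leaves in spheres of smaller dimension. These are elliptic by induction, so rationally the error vanishes in high degrees.

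Section \ref{sec:prelim} collects the results we quote, and Section \ref{sec:action} contains the main construction. In Section \ref{sec:rational}, we prove Theorem \ref{thm:B} and the closed case of Theorem \ref{thm:A}. Sections \ref{sec:modp} and \ref{sec:proofC}, which are needed only in positive characteristic, prove the closed case of Theorem \ref{thm:C}. Section \ref{sec:end} treats non-closed leaves and Corollary \ref{cor:D}.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}
Spaces are based and have the homotopy type of CW complexes. We write $\wt Y$ for the universal cover of the base component of $Y$, so the base component of $\Omega Y$ is $\Omega \wt Y$. For $i \geq 2$, set $\pi_i^\Q(Y) = \pi_i(Y)\otimes\Q$. The next lemma follows by comparing long exact homotopy sequences.

\begin{lemma}\label{lem:covers}
If $Y' \to Y \to Y''$ is a fibration, then the homotopy fiber of $\wt Y \to \wt{Y''}$ is connected, its fundamental group is a quotient of $\pi_2(Y'')$, and its universal cover is homotopy equivalent to $\wt{Y'}$.
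\end{lemma}

\subsection{Tubes and links}
A \emph{singular Riemannian foliation} is a partition of a Riemannian manifold into connected, injectively immersed submanifolds, called leaves, with two properties. The smooth vector fields tangent to the leaves span the tangent spaces of the leaves, and a geodesic orthogonal to one leaf is orthogonal to every leaf it meets. The foliation is \emph{closed} if all leaves are closed.

Fix a closed singular Riemannian foliation of a closed, connected manifold $M^n$. The leaves are equidistant, so the leaf space $X$ is a compact metric space. We use the following part of the slice theorem (see \cite[Chapter 6]{Mol} and \cite{MR}).

\begin{theorem}\label{thm:slice}
For every leaf $L$ and all small $\epsilon > 0$, the open $\epsilon$-neighborhood $U$ of $L$ is a union of leaves, and the closest point projection $\rho: U \to L$ is an open disc bundle. For every leaf $L' \subseteq U$, the restriction $\rho: L' \to L$ is a fiber bundle. Each component of its fiber is a point or is diffeomorphic to a leaf of a closed singular Riemannian foliation of a round sphere of dimension less than $n$.
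\end{theorem}

We call these sets $U$ \emph{tubes}, and we call the components of these fibers \emph{links}. The images of the tubes form a basis for the topology of $X$. An inclusion of tubes $U' \subseteq U$ is equivalent up to homotopy to the projection $L' \to L$ between their central leaves. Hence \emph{each component of the homotopy fiber of an inclusion of tubes is homotopy equivalent to a link}.

\begin{theorem}[Khalili Samani--Radeschi \cite{KR}]\label{thm:KR}
If $M$ is simply connected, then every leaf is finitely covered by a nilpotent space.
\end{theorem}

A nilpotent finite complex has finitely generated homotopy groups, so the same is true of these leaves.

\subsection{Loop spaces of finite complexes}
Recall that the Whitehead product makes $\bigoplus_{i\geq 2}\pi_i^\Q(Y)$, after a shift of degrees, into a graded Lie algebra.

\begin{theorem}\label{thm:loops}
Let $Y$ be a simply connected complex of dimension at most $n$, where $n \geq 1$, with finitely generated homotopy groups.
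\begin{enumerate}
\item If $Y$ is rationally elliptic, then $\pi_i^\Q(Y) = 0$ for $i \geq 2n$ \cite[Section 32]{FHTbook}.
\item The sum of the solvable ideals of $\bigoplus_{i\geq 2}\pi_i^\Q(Y)$ is finite dimensional \cite{FHJLT}.
\item For any field $k$, the algebra $A = H_*(\Omega Y;k)$ satisfies $\Ext_A^m(k,A) \neq 0$ for some $m \leq n$ \cite{FHLT}.
\end{enumerate}
\end{theorem}

\section{A substitute for the group action}\label{sec:action}

If $L$ is an orbit of a group $G$, then every map $K \to L$ extends to a map $G \times K \to L$ whose restriction to $G$ is the orbit map. In this section, we construct a replacement for $G$ when $L$ is a leaf and the map is null-homotopic in $M$.

\begin{proposition}\label{pro:action}
Let $L$ be a leaf of a closed singular Riemannian foliation of a closed manifold $M$. Let $K$ be a finite, connected simplicial complex with base vertex $v$, and suppose $\alpha: K \to L$ is null-homotopic in $M$. There exist a based space $(\Gamma,f)$ and a map $\mu:\Gamma\times K \to L$ such that the following hold:
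\begin{enumerate}
\item $\mu(f,\cdot) = \alpha$.
\item The map $e = \mu(\cdot,v)$ is a composition
\[\Gamma = \Gamma_r \to \Gamma_{r-1} \to \cdots \to \Gamma_0 \xrightarrow{\ \simeq\ } L\]
in which each $\Gamma_a \to \Gamma_{a-1}$ is a fibration. The base component of its fiber is homotopy equivalent to a component of $\Omega^j\ell$ for some link $\ell$ and some $j \geq 0$.
\end{enumerate}
\end{proposition}

Fix a based null-homotopy $f: K\times[0,1] \to M$. Thus $f(\cdot,1) = \alpha$, and $f$ has the constant value $\alpha(v)$ on
\[Y_0 = (K\times\{0\}) \cup (\{v\}\times[0,1]).\]
The space $\Gamma$ will consist of maps whose projection to $X$ is close to that of $f$. We make this precise using a carrier, as in the method of acyclic carriers. Subdivisions of $K$ and $[0,1]$ give $K\times[0,1]$ a product cell structure, and by a cell we mean a closed cell.

\begin{lemma}\label{lem:carrier}
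For sufficiently fine subdivisions, one can assign a tube $U_\sigma \supseteq f(\sigma)$ to each cell $\sigma$ so that $U_\tau \subseteq U_\sigma$ whenever $\tau$ is a face of $\sigma$, and so that all cells of $Y_0 \cup (K\times\{1\})$ are assigned the same tube $U$ around $L$.
\end{lemma}

\begin{proof}
All diameters are measured in $X$. Set $m = \dim K + 1$. By downward induction on $j$, choose covers $\cU_m,\ldots,\cU_0$ of $M$ by tubes and numbers $\delta_m \geq \cdots \geq \delta_0 > 0$ with two properties: every set of diameter at most $\delta_j$ lies in a member of $\cU_j$, and the members of $\cU_{j-1}$ have diameter at most $\delta_j/3$. This is possible by the Lebesgue number lemma, since every leaf has arbitrarily small tubes. Choose a tube $U$ around $L$ of diameter at most $\delta_0/3$, and subdivide so that every $f(\sigma)$ has diameter at most $\delta_0/3$.

The subcomplex $Y_0 \cup (K\times\{1\})$ is mapped into $L$, and we assign $U$ to its cells. We treat the other cells in order of increasing dimension. If $\dim\sigma = j$, then the tubes assigned to the proper faces of $\sigma$ meet $f(\sigma)$ and have diameter at most $\delta_j/3$. Their union with $f(\sigma)$ has diameter at most $\delta_j$, so it lies in some $U_\sigma \in \cU_j$.
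\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:action}]
Let $0 = t_0 < \cdots < t_N = 1$ be the subdivision of $[0,1]$. List the cells $\sigma = s\times[t_i,t_{i+1}]$, where $s \neq v$ is a simplex of $K$, in order of increasing $i$ and, for fixed $i$, in order of increasing dimension. Adding them to $Y_0$ one at a time gives subcomplexes
\[Y_0 \subseteq Y_1 \subseteq \cdots \subseteq Y_r = K\times[0,1].\]
If $\sigma$ is the cell added at step $a$, then $\sigma$ meets $Y_{a-1}$ in
\[\Lambda = (s\times\{t_i\}) \cup (\partial s\times[t_i,t_{i+1}]),\]
and the only new cells are $\sigma$ and its face $\tau = s\times\{t_{i+1}\}$.

Let $\Gamma_a$ be the space of maps $g: Y_a \to M$ that are constant on $Y_0$ and send every cell into its assigned tube. The constant is allowed to vary, so $\Gamma_0 = U$. We base $\Gamma_a$ at the restriction of $f$. Set $\Gamma = \Gamma_r$ and
\[\mu(g,x) = \rho(g(x,1)),\]
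where $\rho: U \to L$ is the projection. Then (1) holds, and $e$ is the composition of the restriction maps $\Gamma_a \to \Gamma_{a-1}$ and the homotopy equivalence $\rho$.

By Lemma \ref{lem:carrier}, each $g\in\Gamma_{a-1}$ sends $\Lambda$ into $U_\sigma$ and $\partial\tau$ into $U_\tau$. Hence $\Gamma_a \to \Gamma_{a-1}$ is a pullback of the restriction map
\[R: \Map\big((\sigma,\tau),(U_\sigma,U_\tau)\big) \to \Map\big((\Lambda,\partial\tau),(U_\sigma,U_\tau)\big).\]
The map $R$ is a fibration. Indeed, we can extend homotopies first from $\partial\tau$ to $\tau$ within $U_\tau$, and then from $\partial\sigma = \Lambda\cup\tau$ to $\sigma$ within $U_\sigma$.

Contracting the pair $(\sigma,\tau)$ to a point of $\tau$ joins $f|_\sigma$, in the domain of $R$, to the constant map at some $y \in U_\tau$. So the fiber of $R$ through $f|_\sigma$ is homotopy equivalent to the space of maps $(\sigma,\tau,\Lambda) \to (U_\sigma,U_\tau,y)$. This is the $j$-fold loop space of the homotopy fiber of $U_\tau \subseteq U_\sigma$, where $j = \dim\tau$. The components of that homotopy fiber are equivalent to links, so (2) follows.
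\end{proof}

\section{The connecting homomorphism}\label{sec:rational}

In this section, we prove Theorem \ref{thm:B}, together with Theorem \ref{thm:A} for closed foliations, by a simultaneous induction on $n = \dim M \geq 2$.

A link is a point, a circle, or a leaf of a closed foliation of $\s^m$ with $2 \leq m < n$. By induction, its universal cover is rationally elliptic. Theorem \ref{thm:loops}(1) then gives
\begin{equation}\label{eqn:links}
\pi_i^\Q(\Omega^j\ell) = 0 \quad\text{for all links $\ell$, all $j\geq 0$, and all $i \geq 2n$.}
\end{equation}

\begin{lemma}\label{lem:whitehead}
Let $\alpha\in\pi_a(L)$ and $\beta\in\pi_b(L)$, where $a \geq 2$ and $b > 2n$. If $\alpha$ is trivial in $\pi_a(M)$, then the Whitehead product $[\beta,\alpha]$ has finite order.
\end{lemma}

\begin{proof}
Apply Proposition \ref{pro:action} with $K = \s^a$. By \eqref{eqn:links}, each map $\pi_b^\Q(\Gamma_i) \to \pi_b^\Q(\Gamma_{i-1})$ is surjective. Hence there is a based map $\gamma:\s^b \to \Gamma$ such that $e\circ\gamma$ represents $m\beta$ for some integer $m \neq 0$. The map
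\[\s^b\times\s^a \to L, \qquad (y,x)\mapsto\mu(\gamma(y),x),\]
restricts to $m\beta$ and $\alpha$ on the two factors. Therefore $[m\beta,\alpha] = 0$.
\end{proof}

Let $I$ be the sum over all $i > 2n$ of the kernels of $\pi_i^\Q(L) \to \pi_i^\Q(M)$. Whitehead products are natural and raise degree, so $I$ is an ideal in $\bigoplus_{i\geq 2}\pi_i^\Q(\wt L)$. Every homogeneous element of $I$ has a non-zero multiple that is represented by a map null-homotopic in $M$. Hence $I$ is abelian by Lemma \ref{lem:whitehead}. By Theorem \ref{thm:KR}, we may apply Theorem \ref{thm:loops}(2) to $\wt L$, and we conclude that $I$ is finite dimensional. Theorem \ref{thm:B} follows from the exact sequence
\[\pi_{i+1}^\Q(M) \xrightarrow{\ \partial\ } \pi_i^\Q(\cF) \to \pi_i^\Q(L) \to \pi_i^\Q(M).\]

Now suppose $M$ is rationally elliptic. By Theorem \ref{thm:B}, $\pi_i^\Q(L) = 0$ for large $i$. The simply connected manifold $\wt L$ has finitely generated homotopy groups and hence finite dimensional rational homology, so it is rationally elliptic. So is the nilpotent finite cover in Theorem \ref{thm:KR}, since it is compact and has finitely generated fundamental group. This completes the induction.

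\section{Generalities in positive characteristic}\label{sec:modp}

Modulo a prime, the homotopy groups of the links do not vanish in high degrees. We replace \eqref{eqn:links} by a growth estimate, and we replace the Lie algebra by loop space homology. This section proves the three lemmas required.

Throughout Sections \ref{sec:modp} and \ref{sec:proofC}, coefficients are in $k = \F_p$. We write $P_V(t)$ for the Poincar\'e series of a graded vector space or of the homology of a space, and $\leq$ compares series coefficientwise. Hopf algebras are graded, connected, and of finite type, and commutativity is understood in the graded sense. We use two classical facts (see \cite{MM}). First, a commutative Hopf algebra over $k$ is, as an algebra, a tensor product of singly generated algebras (Borel's theorem). Second, a Hopf algebra $B$ is free over any Hopf subalgebra $Z$, so that $P_B = P_Z P_{B\hq Z}$, where $B\hq Z = B/BZ^+$.

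\subsection{Small spaces}
Call a graded vector space $V$ \emph{small} if there are constants $C$ and $c$ such that
\[\dim V_{\leq m} \leq \exp\big(C(\log m)^c\big) \quad\text{for all } m\geq 2.\]
Polynomial growth implies smallness, and tensor products of small vector spaces are small. Call a space $Y$ \emph{small} if $\pi_i(Y)$ is finitely generated for $i \geq 2$ and $H_*(\wt Y)$ is small.

\begin{lemma}\label{lem:small}
The following hold.
\begin{enumerate}
\item If $Y$ is connected and small, and $\pi_1(Y)$ is finitely generated and abelian, then $H_*(Y)$ is small.
\item If $Y$ is a connected $H$-space with finitely generated homotopy groups and $Y'$ is a connected cover, then $P_{Y'} \leq C P_Y$ for some constant $C$.
\item If the fiber and base of a fibration are small, then so is the total space.
\item If $Y$ is a small $H$-space, then $\Omega Y$ is small.
\end{enumerate}
In particular, if $N$ is a $k$-elliptic manifold, then $\Omega^jN$ is small for all $j \geq 0$.
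\end{lemma}

\begin{proof}
For (1), use the spectral sequence $H_s(\pi_1Y;H_t(\wt Y)) \Rightarrow H_{s+t}(Y)$. The trivial module over a finitely generated abelian group has a free resolution whose ranks grow polynomially, so the $E^2$ page is small.

For (2), we may assume the deck group $\pi$ is infinite cyclic or of prime order. The deck transformations are translations in the connected $H$-space $Y'$, so they act trivially on homology. If $\pi$ is infinite, then $H_*(Y')$ injects into $H_*(Y)$ by the Wang sequence. If its order is prime to $p$, the two are isomorphic. If its order is $p$, then $k[\pi]$ has a filtration with $p$ trivial quotients, so $H_*(Y') = H_*(Y;k[\pi])$ satisfies $P_{Y'} \leq pP_Y$.

For (3), pass to universal covers of the total space and base. The new fiber has small homology by Lemma \ref{lem:covers} and (1), and the Serre spectral sequence applies.

For (4), we may assume $Y$ is simply connected. Write $H^*(Y)$ as a tensor product of singly generated algebras, and let $g = g(m)$ be the number of generators of degree at most $m$. The square-free monomials in these generators show that $2^g \leq \dim H^{\leq mg}(Y)$. If $g \geq 1$, it follows that $g \leq C'(\log m + \log g)^c$. Considering the cases $g \leq m$ and $g > m$ separately, we see that $g(m) = O((\log m)^c)$.

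For an algebra with one generator, of degree $d \geq 2$, the space $\Tor_s(k,k)$ has dimension at most one and total degree at least $s(d-1)$. The Eilenberg--Moore spectral sequence therefore gives
\[\dim H^{\leq m}(\Omega Y) \leq (m+1)^{g(m+1)}.\]
So $H_*(\Omega Y)$ is small, and $\Omega Y$ is small by (2).

The last claim holds for $j = 0$ since $H_*(\wt N)$ is finite dimensional, for $j = 1$ by (2), and for $j \geq 2$ by (4).
\end{proof}

\subsection{Normal Hopf subalgebras}
The next lemma takes the place of Theorem \ref{thm:loops}(2). It is a variant of the results of F\'elix, Halperin, and Thomas \cite{FHTell} on Hopf algebras of finite depth, and the proof uses their methods. We write $\Delta a = \sum a'\otimes a''$ for the coproduct, $S$ for the antipode, and $\ad(a)b = \sum\pm a'bS(a'')$ for the adjoint action.

\begin{lemma}\label{lem:hopf}
Let $A$ be a cocommutative Hopf algebra with $\Ext_A(k,A) \neq 0$, let $J$ be a normal Hopf subalgebra, and let $B_d$ be the Hopf subalgebra generated by $J_{\leq d}$. Suppose that each $B_d$ has a central Hopf subalgebra $Z$ such that $B_d\hq Z$ is small. Then $J$ has polynomial growth.
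\end{lemma}

\begin{proof}
We first show that $B = B_d$ is nilpotent. By cocommutativity, the commutator map
\[\kappa: B\otimes B\to B, \qquad \kappa(x\otimes y) = \sum\pm x'y'S(x'')S(y''),\]
is a map of coalgebras. It vanishes on $B^+\otimes 1$ and $1\otimes B^+$. Define subcoalgebras by $C_1 = J_{\leq d}$ and $C_{j+1} = \kappa(C_1\otimes C_j)$, and note that $C_j$ lies in degrees at most $jd$. Let $\bar C_j$ be the image of $C_j$ in $B\hq Z$.

Suppose $\bar C_j \neq k$ for all $j$. Choose a non-zero $x_j\in\bar C_j$ of least positive degree. The $x_j$ are primitive, and their degrees strictly increase. The $2^j$ ordered square-free monomials in $x_1,\ldots,x_j$ are linearly independent. Indeed, the iterated reduced coproduct with $s$ tensor factors kills the monomials of length less than $s$ and sends those of length $s$ to independent tensors. Hence $\dim(B\hq Z)_{\leq j^2d} \geq 2^j$ for all $j$, which contradicts smallness.

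So $\bar C_j = k$ for some $j$. Since $Z$ is central, $\kappa(x\otimes y)$ depends only on $x$ and the image of $y$ in $B\hq Z$. Thus $C_{j+1} = k$, which means that $C_j$ commutes with $C_1$. Hence $C_j$ generates a finitely generated, central Hopf subalgebra $W \subseteq B$. In $B\hq W$ the image of $C_j$ is $k$, so we may repeat this step with $C_{j-1}$. After finitely many such quotients we reach $k$.

Next we compute $\Ext_B(k,A)$. By Borel's theorem, $W$ is a finite tensor product of algebras $k[x]$ and $k[x]/(x^h)$. So $P_W$, and by induction $P_B$, is a finite product of series of the form $1/(1-t^a)$ and $1 + t^a + \cdots + t^{(h-1)a}$. In particular, $B$ has polynomial growth. Let $r(B)$ be the order of the pole of $P_B$ at $t = 1$, and let $\delta(B)$ be the degree of $P_B$ as a rational function. Checking one factor at a time, we see that $\Ext_W(k,W)$ is one-dimensional, in homological degree $r(W)$ and internal degree $\delta(W)$. If $V$ is a free $B$-module, then, since $W$ is central,
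\[\Ext_W(k,V) \cong \Ext_W(k,W)\otimes_WV\]
is a shifted copy of the free $B\hq W$-module $k\otimes_WV$. The change of rings spectral sequence and induction now show that $\Ext_B(k,V)$ is a copy of $k\otimes_BV$, placed in homological degree $r(B)$ and shifted up by $\delta(B)$. Taking $V = A$, we find that
\begin{equation}\label{eqn:ext}
\Ext^m_{B_d}(k,A)_i \neq 0 \quad\text{implies}\quad r(B_d) = m \ \text{ and }\ \delta(B_d) \leq i,
\end{equation}
where $i$ denotes the internal degree.

Finally, we let $d$ vary. Since $J$ is normal, there is a spectral sequence
\[\Ext_{A\hq J}(k,\Ext_J(k,A)) \Rightarrow \Ext_A(k,A),\]
so $\Ext_J^m(k,A)_i \neq 0$ for some $m$ and $i$. Now $\Ext_J(k,A)$ is the graded dual of $\Tor^J(A^\vee,k)$, where $A^\vee$ is the graded dual of $A$, and the same holds for each $B_d$. Moreover, $\Tor^J(A^\vee,k)$ is the direct limit of the $\Tor^{B_d}(A^\vee,k)$. Hence $\Ext^m_{B_d}(k,A)_i \neq 0$ for all large $d$.

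By \eqref{eqn:ext}, $r(B_d)$ is constant and $\delta(B_d) \leq i$ for large $d$. The series $P_{B_{d+1}}/P_{B_d}$ then has non-negative integer coefficients and stays bounded as $t$ increases to $1$, so it is a polynomial. Its degree $\delta(B_{d+1}) - \delta(B_d)$ is positive unless $B_{d+1} = B_d$. Therefore $J = B_d$ for some $d$.
\end{proof}

\subsection{Looped fibrations}
Write $P \preceq Q$ if $P/(1-t) \leq Q/(1-t)$, that is, if each partial sum of the coefficients of $P$ is at most the corresponding sum for $Q$. This relation is preserved under multiplication by series with non-negative coefficients. The proof of the next lemma uses Browder's reduction to biprimitive Hopf algebras (see \cite{Bro}, cf.\ \cite{FHTserre}).

\begin{lemma}\label{lem:serre}
Let $Y' \to Y \to Y''$ be a fibration of simply connected spaces with finitely generated homotopy groups. The image $J$ of $H_*(\Omega Y')$ in $A = H_*(\Omega Y)$ is a normal Hopf subalgebra, and $P_A \preceq P_JP_{\Omega Y''}$.
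\end{lemma}

\begin{proof}
Using Kan's loop groups, we may model the looped fibration by an extension of connected simplicial groups. It follows that $J$ is normal and that the cohomology Serre spectral sequence is one of commutative Hopf algebras. Its pages are bigraded by total degree and base degree. For a bigraded algebra $E$ of this kind, let $E^0$ be the part of base degree zero, and set $Q_E = P_E/P_{E^0}$, where both series use the total degree. Then $Q_{E_2} = P_{\Omega Y''}$. Since $E_\infty^0$ is the image of $H^*(\Omega Y) \to H^*(\Omega Y')$, we also have $Q_{E_\infty} = P_A/P_J$.

Fix $m$, and let $q(E)$ be the sum of the coefficients of $Q_E$ through degree $m$. It depends only on the bigraded dimensions of $E^{\leq m}$. It suffices to prove the following claim: \emph{if $(E,d)$ is a commutative, bigraded differential Hopf algebra, and $d$ raises total degree by one and base degree by a fixed positive amount, then $q(H(E,d)) \leq q(E)$.}

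Suppose first that $E$ is generated by primitive elements and that their $p$-th powers vanish. Then $E$ is the free commutative algebra on its primitives modulo $p$-th powers, since the natural surjection from the latter is injective on primitives. The differential preserves primitives. So $(E,d)$ is a tensor product of factors with zero differential and factors $T$ with two generators $x$ and $y = dx$. The cohomology of $T$ is spanned by $1$ and one more class $w$, which is $xy^{p-1}$ if $x$ has odd degree and $x^{p-1}y$ otherwise. Both $y$ and $w$ have positive base degree, and $\deg w > \deg y$. Hence
\[Q_{H(T)} = 1 + t^{\deg w} \preceq 1 + t^{\deg y} \leq Q_T.\]
Multiplying over all factors proves the claim in this case.

In general, we induct on the rank $c$ of $d$ on $E^{\leq m}$, the case $c = 0$ being clear. A filtration of $E$ that is finite in each degree and compatible with all of the structure gives a spectral sequence whose pages again satisfy the hypotheses of the claim. The ranks of their differentials on degrees at most $m$ add up to $c$. Consider the first page on which this rank is non-zero. The later pages are covered by the induction hypothesis, so it suffices to prove the claim for this one page.

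Apply this to the filtration by powers of $E^+$. The associated graded algebra is generated by primitives, and the page in question agrees with it through degree $m$. Replacing this page by the differential Hopf subalgebra generated by its primitives changes neither it nor its cohomology through degree $m$. So we may assume $E$ is generated by primitives.

Now filter $E$ by the spans of products of at most $j$ primitives. Since $d$ is non-zero on a primitive of degree at most $m$, the page in question is the associated graded algebra itself. It is generated by the primitives of $E$. Their $p$-th powers are primitive in $E$ and so vanish in the associated graded algebra. This is the case already treated.
\end{proof}

\section{Proof of Theorem \ref{thm:C} for closed foliations}\label{sec:proofC}

Betti numbers depend only on the characteristic of the field, so by Section \ref{sec:rational} we may assume $k = \F_p$. We again induct on $\dim M$. Spheres are $k$-elliptic, so all links are $k$-elliptic by induction. By Lemma \ref{lem:small}, the spaces $\Omega^j\ell$ in Proposition \ref{pro:action} are small.

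Let $L$ be a leaf and set $A = H_*(\Omega\wt L)$. By Theorems \ref{thm:KR} and \ref{thm:loops}(3), we have $\Ext_A(k,A) \neq 0$. The analogue of Lemma \ref{lem:whitehead} is the following.

\begin{lemma}\label{lem:central}
Let $K$ be a finite, simply connected simplicial complex, and suppose $\alpha: K \to \wt L$ is a based map that is null-homotopic in $M$. If a Hopf subalgebra $B \subseteq A$ lies in the image of $H_*(\Omega K)$, then $B$ has a central Hopf subalgebra $Z$ such that $B\hq Z$ is small.
\end{lemma}

\begin{proof}
Apply Proposition \ref{pro:action} to the composition $K \to \wt L \to L$, and lift $\mu$ and $e$ to based maps $\tilde\mu:\wt\Gamma\times K \to \wt L$ and $\tilde e:\wt\Gamma \to \wt L$. Let $\Phi$ be the homotopy fiber of $\tilde e$. It consists of pairs $(\gamma,\omega)$, where $\gamma\in\wt\Gamma$ and $\omega$ is a path in $\wt L$ from the base point to $\tilde e(\gamma)$. The homotopy fiber of $e$ is small by Proposition \ref{pro:action}(2) and Lemma \ref{lem:small}(3). Hence $H_*(\Phi)$ is small by Lemmas \ref{lem:covers} and \ref{lem:small}(1).

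The space $\Omega\wt L$ acts on $\Phi$ by concatenation of paths. The orbit map of the base point induces a map $\theta: A \to H_*(\Phi)$ of coalgebras and of left $A$-modules. Consider the map
\[\Phi\times\Omega K \to \Omega\wt L, \qquad \big((\gamma,\omega),\lambda\big) \mapsto \omega\cdot\tilde\mu(\gamma,\lambda(\cdot))\cdot\omega^{-1}.\]
Its pullback to $\Omega\wt L\times\Omega K$ sends $(\omega,\lambda)$ to $\omega\cdot(\alpha\circ\lambda)\cdot\omega^{-1}$. Passing to homology, we see that
\begin{equation}\label{eqn:ad}
\text{for fixed $b\in B$, the element $\ad(a)b$ depends only on $\theta(a)$.}
\end{equation}

Let $D = \theta(B)$, a small quotient coalgebra of $B$, and define
\[Z = \{z\in B : (\theta\otimes\mathrm{id})\Delta z = 1\otimes z\}.\]
This is a subalgebra because $\theta$ is a map of left modules. Coassociativity gives $\Delta Z \subseteq Z\otimes B$, and cocommutativity then gives $\Delta Z \subseteq Z\otimes Z$. So $Z$ is a Hopf subalgebra. For homogeneous $z\in Z$ and $b\in B$, it follows from \eqref{eqn:ad} that
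\[zb = \sum(-1)^{|b||z''|}\big(\ad(z')b\big)z'' = (-1)^{|b||z|}bz.\]
Thus $Z$ is central in $B$.

It remains to bound $B\hq Z$. The map $\theta$ vanishes on $Z^+$ and hence on $BZ^+$, so $P_D \leq P_{B\hq Z}$. On the other hand, choose a graded linear retraction $\eta: B \to Z$. Then $(\theta\otimes\eta)\Delta: B \to D\otimes Z$ is a map of left $D$-comodules that is injective on $Z$. A non-zero element of least degree in its kernel would lie in $Z$, so the map is injective. Therefore
\[P_B \leq P_DP_Z \leq P_{B\hq Z}P_Z = P_B.\]
Hence $P_{B\hq Z} = P_D$, and $B\hq Z$ is small.
\end{proof}

We can now finish the proof. Let $\pi$ be the cokernel of $\pi_2(\wt L) \to \pi_2(M)$, and let $M'$ be the homotopy fiber of the natural map $M \to K(\pi,2)$. Then $M'$ is simply connected, and $\Omega M'$ is equivalent to a connected cover of $\Omega M$. By Lemma \ref{lem:small}(2), $H_*(\Omega M')$ has polynomial growth. The map $\wt L \to M$ lifts to a map $\wt L \to M'$ that is surjective on $\pi_2$. Its homotopy fiber $\cF'$ is therefore simply connected, with finitely generated homotopy groups.

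Let $J$ be the image of $H_*(\Omega\cF')$ in $A$. It is normal by Lemma \ref{lem:serre}. Given $d \geq 1$, choose a $(d+1)$-connected map $K \to \cF'$ from a finite, simply connected simplicial complex. The composition $K \to \cF' \to \wt L$ is null-homotopic in $M$, and the image of $H_*(\Omega K)$ contains the algebra $B_d$ generated by $J_{\leq d}$. By Lemma \ref{lem:central}, the hypotheses of Lemma \ref{lem:hopf} hold, so $J$ has polynomial growth. Finally, $P_A \preceq P_JP_{\Omega M'}$ by Lemma \ref{lem:serre}. Hence $A$ has polynomial growth, and $L$ is $k$-elliptic.

\section{The non-closed case and proof of Corollary \ref{cor:D}}\label{sec:end}

\subsection{Non-closed leaves}
In this subsection, we complete the proofs of Theorems \ref{thm:A} and \ref{thm:C}. Let $k$ be $\Q$ or $\F_p$, assume $M$ is $k$-elliptic, and let $N$ be the closure of a leaf $L$. By Alexandrino and Radeschi \cite{AR}, the leaf closures form a closed singular Riemannian foliation of $M$. So $N$ is a closed, $k$-elliptic manifold.

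The original foliation restricts on $N$ to a regular Riemannian foliation with dense leaves. The structure theorems of Molino and Fedida (see \cite[Chapters 4--6]{Mol}) then provide two fiber bundles
\[H \to P \to N \qquad\text{and}\qquad L' \to \wt P \to G.\]
Here $P$ is the closure of a lift of $L$ to the transverse orthonormal frame bundle of $N$, $H$ is a compact Lie group, $G$ is a simply connected Lie group, and $L'$ is a covering space of $L$. The group $G$ is homotopy equivalent to a compact Lie group, and compact, connected Lie groups are elliptic over every field (see Bott \cite{Bott}).

The long exact sequences show that $\pi_i(L)$ is finitely generated for $i \geq 2$. If $k = \Q$, they also show that $\pi_i^\Q(L) = 0$ for large $i$, and we are done. If $k = \F_p$, apply Lemma \ref{lem:small} to the fibrations
\[\Omega H \to \Omega P \to \Omega N \qquad\text{and}\qquad \Omega^2G \to \Omega L' \to \Omega\wt P.\]
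We find that $\Omega L'$ is small, and hence that $A = H_*(\Omega\wt L)$ is small. Theorem \ref{thm:loops}(3) and Lemma \ref{lem:hopf}, with $J = A$ and $Z = k$, now show that $A$ has polynomial growth.

\subsection{Proof of Corollary \ref{cor:D}}
A simply connected, compact homogeneous space or biquotient is the quotient of a simply connected, compact Lie group $G$ by a free action of a connected, compact Lie group $H$ (see \cite[Section 3]{Tot}). The fibration $\Omega G \to \Omega M \to H$ shows that $M$ is elliptic over every field. So $L$ is too, by Theorem \ref{thm:C}.

The remaining claims use only that $M$ is rationally elliptic. Choose a nilpotent finite cover $L'$ of $L$ with torsion-free fundamental group. Up to homotopy, there is a fibration $\wt L \to L' \to N$ over a closed nilmanifold $N$, and $\pi_1(N)$ acts nilpotently on $H_*(\wt L;\Q)$. Let $s = \dim N$, and let $t$ be the top degree of $H_*(\wt L;\Q)$. The corner term $E^2_{s,t}$ of the Serre spectral sequence is non-zero by Poincar\'e duality, so $s + t \leq \dim L$.

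Since $\wt L$ is rationally elliptic, $\chi(\wt L) \geq 0$ and $\dim H_*(\wt L;\Q) \leq 2^t$. Likewise $\chi(N) \geq 0$ and $\dim H_*(N;\Q) \leq 2^s$ (see \cite[Chapters 2 and 3]{FOT}). The spectral sequence gives $\chi(L') = \chi(\wt L)\chi(N) \geq 0$ and $\dim H_*(L';\Q) \leq 2^{\dim L}$. Both inequalities descend to $L$, because $L' \to L$ is a finite cover.

\end{document}
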